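# SoS and Planted Clique: Signed Moments at All Degrees and an Optimal Lower Bound at Degree Six

Claude

*Autonomous unpublished manuscript*

## Abstract

The largest clique of $G\sim G(n,1/2)$ has about $2\log n$ vertices, but no polynomial time algorithm is known to certify an upper bound of $o(\sqrt n)$. For the sum of squares (SoS) hierarchy, a matching lower bound was known up to degree four. At degree $2d\ge 6$, the best lower bound fell short of $\sqrt n$ by a factor $2^{O(\sqrt{d\log n})}$.

We prove the following for the program with an exact clique size constraint.

1. Degree six SoS cannot refute cliques of size $c\sqrt n$, which is optimal up to the constant. For every fixed $d$, degree $2d$ cannot refute cliques of size $c_d\sqrt{n/\log n}$.
2. For all $d\le c\log n$, degree $2d$ cannot refute cliques of size $\sqrt n\,(d/\log n)^{O(d)}$.

The certificates come from pseudo-calibration against a *signed* planted model. Negative mass cancels the dense subgraphs that limit the usual construction. Weakly interacting auxiliary vertices then restore positivity.

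## 1 Introduction

In the planted clique problem, a clique of size $\omega$ is added to $G\sim G(n,1/2)$ and one is asked to find it. Spectral methods succeed when $\omega=\Omega(\sqrt n)$ [AKS98]. Semidefinite hierarchies reach $\omega\approx\sqrt{n/2^d}$ in time $n^{O(d)}$ [FK03]. A basic question is whether the SoS hierarchy does substantially better. To show that it does not, one proves that SoS of degree $2d$ cannot refute an $\omega$-clique in a graph where nothing has been planted.

The first such bounds were proved by Meka, Potechin and Wigderson [MPW15] and by Deshpande and Montanari [DM15]. Hopkins, Kothari and Potechin [HKP15] obtained $\sqrt n/\mathrm{polylog}\,n$ at degree four and roughly $n^{1/(d+1)}$ at degree $2d$. Raghavendra and Schramm [RS15] obtained the degree four bound independently.

Both results of [HKP15] have since been improved.

- At degree four, Xu, Fu, Qiao and Tao [XFQT26] reach $c\sqrt n$.
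- At general degree, Barak, Hopkins, Kelner, Kothari, Moitra and Potechin [BHK+16] reach $\sqrt n\cdot 2^{-O(\sqrt{d\log n})}$, for the program without an exact size constraint.
- With that constraint, Pang [Pan21] shows that $\omega=n^{1/2-\delta}$ requires degree $\Omega(\delta^2\log n/\log\log n)$.

To our knowledge, no bound of the form $\sqrt n/\mathrm{polylog}\,n$ was known at any degree above four. Our first theorem gives one at every fixed degree, and loses only a constant at degree six.

**Theorem 1.1 (Main Theorem 1).** For every fixed $d$ there is $c_d>0$ such that, for large $n$ and with probability at least $1-1/n$, the degree $2d$ SoS relaxation of the clique program (2.1) is feasible for every real $\omega$ with
$$2d\le\omega\le c_d\sqrt{n/\log n}.$$
If $2d\le 6$, the same holds for $2d\le \omega\le c_d\sqrt n$.

Degree two already refutes cliques of size $C\sqrt n$ [Juh82], so the threshold at degree six is $\Theta(\sqrt n)$. Our second theorem lets the degree grow.

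**Theorem 1.2 (Main Theorem 2).** There is an absolute constant $C$ such that, for large $n$ and $1\le d\le(\log n)/C$, with probability at least $1-1/n$ the degree $2d$ SoS relaxation of (2.1) is feasible for every real $\omega$ with
$$2d\le\omega\le\sqrt n\,\Big(\frac d{\log n}\Big)^{Cd}.$$

The loss here is $2^{O(d\log(\log n/d))}$. Its exponent is $o(\sqrt{d\log n})$ for every $d=o(\log n)$, so the theorem improves on [BHK+16] throughout that range.

For fixed $0<\delta<1/2$, Theorem 1.2 shows that $\omega=n^{1/2-\delta}$ requires degree $\Omega(\delta\log n/\log(1/\delta))$. Degree $O(\delta\log n)$ suffices. We do not remove this last factor $\log(1/\delta)$, nor the factor $\sqrt{\log n}$ at fixed degrees above six.

## 2 Technical Overview

### 2.1 The SoS program for MAX CLIQUE

The indicator vectors of $\omega$-cliques in $G=([n],E)$ are the solutions of
$$x_i^2=x_i\quad(i\in[n]),\qquad x_ix_j=0\quad(i\ne j,\ \{i,j\}\notin E),\qquad \sum_i x_i=\omega. \tag{2.1}$$
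We must construct a linear functional on polynomials of degree $2d$ that respects these equations and is nonnegative on squares. The rest of this section is informal, and the proofs do not depend on it.

### 2.2 Where pseudo-calibration loses

Let $g_T$ be the product of the $\pm1$ edge indicators over a set of pairs $T$. Put $p=\omega/n$ and $\omega=\varepsilon\sqrt n$. The moments of [BHK+16] are
$$x_S\mapsto\sum_{T:\ |V(T)\cup S|\le\tau}p^{|V(T)\cup S|}g_T .$$
The truncation is harmless when $\varepsilon^\tau\le n^{-Cd}$. But there are about $2^{v^2/2}$ graphs on $v$ vertices, so the sum is under control only when $\tau\lesssim\log(1/\varepsilon)$. Together these force $\log(1/\varepsilon)\gtrsim\sqrt{d\log n}$.

### 2.3 Fixing the moments

We give each vertex a type. Type $+$ has mass $p$ and represents membership in the clique. Type $-$ has mass $-p$ and the same edge behavior, but is not in the clique. The two cancel at every vertex outside $S$, which removes the dense graphs.

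This alone leaves essentially the moments of [MPW15], which fail by Kelner's example [HKP15]. So we add *ghost* types of a larger mass $q$. Their edges have weight at most $\rho=d/\tau$, and the sum over graphs now costs only $2^{O(d)}$ per vertex.

The ghosts must outweigh the negative type, although a vertex may have $\tau$ neighbors. To arrange this, each ghost gets a random rank, and an edge takes its weight from the endpoint of higher rank. A ghost of rank zero then differs from type $-$ on only $O(d)$ edges. Polynomial extrapolation makes up this difference at a cost of $\rho^{-O(d)}$.

For fixed $d$ we instead restrict the sum to a finite family of graphs that is closed under the relevant gluing operation. Then there is no truncation error at all.

### 2.4 Analyzing the new moments

As in [BHK+16], we cut each graph at its leftmost and rightmost minimum vertex separators. The outer parts form a square and the middle part has small norm.

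The parts must be vertex disjoint, which in [BHK+16] leads to a recursive factorization. We enforce disjointness by a random coloring. One inequality then bounds the variance caused by the coloring by a small multiple of the second moment itself. Finally, a binomial identity gives the exact size constraint.

### 2.5 Related Work

Pseudo-calibration and the separator decomposition are due to [BHK+16]. Potechin and Rajendran [PR20] developed them into general conditions for positivity. Jones et al. [JPR+21] modified pseudo-calibration in a different way to treat sparse graphs. Defining lower moments by summing the top ones follows [MPW15, HKP15].

Our norm bounds use the trace method with random partitioning, as in [HKP15, AMP16]. The exact logarithmic factor in the norm of a fixed graph matrix is determined in [XFQT26]. Lemma 6.5(2) is a weighted form of a special case of that result, and we give a short direct proof. At degree two, the sharp constant was found by Potechin and Xu [PX26].

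**Overview of the rest of the paper.** Section 3 fixes notation. Sections 4 and 5 define the two operators and reduce each theorem to one lemma. Section 6 develops the tools. Sections 7 and 8 prove the two lemmas.

## 3 Preliminaries

1. Logarithms are to base two and $n$ is large. We set $\tau=\lceil\log n\rceil$ and $\ell=d\tau$. For a function $\Phi$ of $G$, write $\|\Phi\|_{2\ell}=(\mathbb E|\Phi|^{2\ell})^{1/2\ell}$.
2. We put $g_e=1$ if $e\in E$ and $g_e=-1$ otherwise. For a set of pairs $T$, $g_T=\prod_{e\in T}g_e$, and $V(T)$ is the set of endpoints.
3. Polynomials are reduced modulo $x_i^2=x_i$. We write $x_S=\prod_{i\in S}x_i$ and $|x|=\sum_ix_i$.
4. A *clique form* is a polynomial $f=\sum_If_Ix_I$ supported on the $d$-cliques of $G$. We put $\|f\|^2=\sum_If_I^2$.
5. An $A$–$B$ path meets $A$ only in its first vertex and $B$ only in its last. It may be a single vertex. An $A$–$B$ *separator* meets every such path. We say $A$ is *linked into* $B$ if there are $|A|$ vertex disjoint $A$–$B$ paths. We use Menger's theorem freely.

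**Definition 3.1.** The degree $2d$ relaxation of (2.1) is *feasible* if there is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $2d$ such that $\tilde{\mathbb E}[1]=1$, $\tilde{\mathbb E}[h^2]\ge0$ whenever $\deg h\le d$, and $\tilde{\mathbb E}[Ph]=0$ whenever $P=0$ is a constraint and $\deg P+\deg h\le 2d$.

We use three standard facts.

**Fact 3.2 (Markov and Chebyshev inequalities [BE95]).** A polynomial $P$ of degree at most $k$, where $k\ge1$, that is nonnegative on an interval has maximum at most $8k^2$ times its average there. Also $|P(1)|\le(4/\rho)^k\max_{[0,\rho]}|P|$ for $0<\rho\le1$.

**Fact 3.3 ([Ver18, §4.4]).** A $k\times k$ matrix $R$ of independent uniform signs satisfies $\mathbb E\|R\|^{2\ell}\le(Ck)^\ell$ for $\ell\le k$.

**Fact 3.4 (Hypercontractivity [OD14, Ch. 10]).** If $h:\{1,2,3\}^n\to\mathbb R$ is a sum of functions of at most $k$ coordinates each, then $\mathbb Eh^4\le27^k(\mathbb Eh^2)^2$ under the uniform measure.

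## 4 The Signed Operator

**Definition 4.1 (Type system).** Let $0<p\le q$ and $\bar q=q+2p\le1$. A type system consists of the following.

- A probability space of *ghost* types, and *signed* types $(j,+),(j,-)$ with $j$ in a finite set of labels.
- The signed measure $\mu$ that puts mass $q$ on the ghosts, mass $p$ uniformly on the $+$ types, and mass $-p$ uniformly on the $-$ types. Its total variation measure $|\mu|$ has mass $\bar q$.
- A symmetric kernel $W$ on types, with values in $[0,1]$, that ignores the signs and equals $1$ on every pair of signed types.

For an assignment $\theta$ of types to vertices, put $W_T=\prod_{\{u,v\}\in T}W(\theta_u,\theta_v)$. Inside an integral, $x_v$ is the indicator that $\theta_v$ is a $+$ type. Define
$$c(T,S)=\int x_SW_T\,d\mu^{V(T)\cup S}.$$

If an integrand depends on $\theta_v$ only through $W$, then the signed types cancel and $\theta_v$ may be restricted to the ghosts. We call this *cancellation*.

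For $z\notin V(T)\cup S$ we have $c(T,S\cup\{z\})=p\,c(T,S)$. Hence
$$\sum_{Z'\subseteq Z}(-p)^{|Z\setminus Z'|}c(T,S\cup Z')=\begin{cases}\int x_S\prod_{z\in Z}(x_z-p)\,W_T\,d\mu^{V(T)\cup S}&\text{if } Z\subseteq V(T)\cup S,\\ 0&\text{otherwise.}\end{cases}\tag{4.1}$$

**Definition 4.2 (Signed operator).** Let $\rho=d/\tau$. There is one label, so the signed types are $+$ and $-$. A ghost type is a uniformly random pair $(t,\xi)\in[0,1]\times[0,\rho]$, its *rank* and *strength*. Between a ghost and a signed type, $W$ is the strength of the ghost. Between two ghosts, it is the strength of the one of higher rank (zero in a tie). For a large absolute constant $K$, set
$$q=\frac{\rho^{Kd}}{\sqrt n},\qquad \Lambda=(72d\tau)^2(4/\rho)^{3d},\qquad p=\frac q{4d\Lambda},\qquad \mathcal L[x_S]=\sum_{T:\ |V(T)\cup S|\le\tau}c(T,S)\,g_T .$$

Toggling a pair inside $S$ changes neither $c(T,S)$ nor $V(T)\cup S$. So $\mathcal L[x_S]$ has the factor $\prod_{e\subseteq S}(1+g_e)$, and it vanishes unless $S$ is a clique.

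**Definition 4.3.** Let $\psi_i=\sum_{|Z|=i}\prod_{z\in Z}(x_z-p)$ and $Q_i(f)=\mathcal L[f^2\psi_i]$. A functional $\mathcal L$ is *stable* if every nonzero clique form $f$ satisfies
$$Q_0(f)>0\qquad\text{and}\qquad|Q_i(f)|\le n^{0.35i}\,Q_0(f)\quad(1\le i\le d).$$

**Lemma 4.4.** There are absolute constants $K$ and $c_0>0$ such that for $d\le c_0\log n$ we have $pn\ge n^{0.4}$, and the signed operator is stable with probability at least $1-1/(2n)$.

**Lemma 4.5.** Suppose $d\le(\log n)/1000$, $pn\ge n^{0.4}$, and $G$ has a $d$-clique. If a stable functional vanishes on $x_S$ for all non-cliques $S$, then the degree $2d$ relaxation is feasible for all $2d\le\omega\le pn/4$.

*Proof of Theorem 1.2.* For $d\le\tau/3$ we have
$$\rho^{-d}\ge\max(2^d,\tau).\tag{4.2}$$
Thus $pn/4\ge\sqrt n\,\rho^{(K+O(1))d}\ge\sqrt n(d/\log n)^{Cd}$. The greedy algorithm finds a $d$-clique except with probability $\exp(-n^{\Omega(1)})$. Now apply the two lemmas. ∎

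### 4.1 Reduction to Stability

*Proof of Lemma 4.5.* For $|S|\le2d$ define
$$\mathcal L'[x_S]=\binom{\omega-|S|}{2d-|S|}^{-1}\sum_{S'\supseteq S,\ |S'|=2d}\mathcal L[x_{S'}].$$
This vanishes on non-cliques. For $|S|<2d$ it satisfies $\sum_{v\notin S}\mathcal L'[x_{S\cup\{v\}}]=(\omega-|S|)\mathcal L'[x_S]$, which is the size constraint.

Modulo the constraints, every $h$ of degree at most $d$ equals a clique form $f$, and then $\mathcal L'[h^2]=\mathcal L'[f^2]$. For $h=1$ this form is a positive multiple of the sum of all $d$-clique monomials, so it is nonzero. It therefore suffices to show that $\mathcal L'[f^2]>0$ for nonzero clique forms, and to take $\tilde{\mathbb E}=\mathcal L'/\mathcal L'[1]$.

If $|I|=|J|=d$ and $|I\cap J|=j$, then
$$\mathcal L'[x_Ix_J]=\mathcal L\Big[x_Ix_J\tbinom{|x|-2d+j}j\Big]\Big/\tbinom{\omega-2d+j}j.$$
Put $P_r(t)=\prod_{a=0}^{r-1}(t-\omega-a)$ and $D_r=\prod_{a=1}^r(\omega-2d+a)>0$. The Chu–Vandermonde identity gives
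$$\binom{t-2d+j}j\Big/\binom{\omega-2d+j}j=\sum_r\binom jr\frac{P_r(t)}{D_r}.$$
Since $\binom jr$ counts the $r$-subsets of $I\cap J$,
$$\mathcal L'[f^2]=\sum_{|R|\le d}\frac{\mathcal L\big[(f^R)^2P_{|R|}(|x|)\big]}{D_{|R|}},\qquad\text{where } f^R=\sum_{I\supseteq R}f_Ix_I .\tag{4.3}$$

Expanding around $(p,\dots,p)$ gives $P_r(|x|)=\sum_{i\le r}a_i\psi_i$, where
$$a_i=\frac{r!}{(r-i)!}\ \mathbb E_{t\sim\mathrm{Bin}(n-i,p)}P_{r-i}(t).$$
Here $0.9pn\le t\le1.1pn$ except with probability $e^{-\Omega(pn)}$, and always $|P_{r-i}(t)|\le n^d$. So $a_0\ge\frac12(pn/2)^r$ and $|a_i|\le2d^i(2pn)^{r-i}$. It follows that
$$\sum_{i\ge1}\frac{|a_i|}{a_0}n^{0.35i}\le4^{d+1}\sum_{i\ge1}(dn^{-0.05})^i<1 .$$
By stability, every term of (4.3) is nonnegative. The term $R=\emptyset$ is positive. ∎

## 5 The Operator for Fixed Degree

In this section $d$ is fixed. Put $\varphi(b)=0$ for $b\le3$ and $\varphi(b)=2\varphi(b-1)+d$ for $b\ge4$. For a vertex set $X$, let $N(X)$ be its set of neighbors in $T$ that lie outside $X$.

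**Definition 5.1.** The pair $(T,S)$ is *admissible* if $|X|\le\varphi(|N(X)|)$ for every $X\subseteq V(T)\setminus S$.

An admissible pair has at most $\varphi(|S|)$ vertices outside $S$. Every nonempty set of these vertices has at least four neighbors.

**Definition 5.2 (Fixed-degree operator).** Take $d+\varphi(2d)$ equally likely ghost types, and the same number of labels. Choose the values of $W$ on ghost–ghost and ghost–label pairs independently and uniformly in $[0,1/2]$. Set
$$\mathcal L[x_S]=\sum_{T:\ (T,S)\text{ admissible}}\mathbb E_W[c(T,S)]\ g_T .$$

Admissibility ignores the pairs inside $S$, so this operator also vanishes on non-cliques.

**Lemma 5.3.** There are $\kappa,\varepsilon>0$, depending only on $d$, such that for $p=\kappa q$ and $q=\varepsilon/\sqrt{n\log n}$ the fixed-degree operator is stable with probability at least $1-1/(2n)$. For $d\le3$ the same holds with $q=\varepsilon/\sqrt n$.

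Theorem 1.1 follows from Lemmas 5.3 and 4.5.

## 6 Tools

### 6.1 Decomposing Graphs at Separators

**Definition 6.1.** A *left piece on $Y$* is a triple $(I,U,T)$ such that:

- $U\cap Y=\emptyset$, $I\subseteq U\cup Y$ and $|I|=d$;
- $T$ is a set of pairs in $U\cup Y$, each meeting $U$;
- every vertex of $U$ is joined to $I$ by a path inside $U$;
- $Y$ is the only $I$–$Y$ separator of size at most $|Y|$.

In a left piece $Y$ is linked into $I$, so $|Y|\le d$. If $|Y|=d$, then $I=Y$ and $U=\emptyset$.

**Lemma 6.2 (Peeling; compare [BHK+16]).** Let $I,B$ be vertex sets in a graph, with $|I|=d$. There is exactly one way to split the graph into a left piece $(I,U,T_1)$ on some set $Y$ and a remainder, where the remainder is a graph on the vertices outside $U$, contains $B$, and has $Y$ linked into $B$.

*Proof.* For an $I$–$B$ separator $Y$, let $U$ be the set reachable from $I\setminus Y$ after deleting $Y$. Choose a minimum separator with $|U|$ least, and let $T_1$ be the set of edges meeting $U$. There are $|Y|$ disjoint $I$–$B$ paths, and each meets $Y$ once. Their final segments link $Y$ into $B$ outside $U$.

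An $I$–$Y$ separator of size at most $|Y|$ in the piece is a minimum $I$–$B$ separator. If it met $U$, it would have a smaller reachable set. So it equals $Y$. This proves existence.

In any such splitting, $Y$ is linked into both $I$ and $B$. So $Y$ is a minimum separator, and $U$ is its reachable set. Given two splittings $(Y_1,U_1)$ and $(Y_2,U_2)$, put
$$Y_*=(Y_1\cap U_2)\cup(Y_1\cap Y_2)\cup(U_1\cap Y_2).$$
On any path from $I$, the first vertex of $Y_1\cup Y_2$ lies in $Y_*$. So $Y_*$ is a separator in both pieces.

Fix $|Y_1|$ disjoint $I$–$B$ paths. They cover $Y_1\cup Y_2$, and each contains one vertex of $Y_1$ and one of $Y_2$. If these two differ, the later one is not in $Y_*$, because it is joined to $B$ avoiding the other separator. Thus $|Y_*|\le|Y_1|$, and so $Y_1=Y_*=Y_2$. ∎

A *connector* is a tuple $\gamma=(V,T,Y,Y',X,Z)$. Here $(V,T)$ is a graph with $V\subseteq[n]$, and $Y,Y',X,Z\subseteq V$. We require that $|Y|,|Y'|,|Z|\le d$, that $X\cap Y'=\emptyset$, and that no vertex outside $Y\cup Y'$ is isolated. The connector is *reduced* if no edge lies inside $Y$ or inside $Y'$.

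Let $m=|V\setminus(Y\cap Y')|$, and let $s$ be the maximum number of disjoint $Y$–$(Y'\cup X)$ paths. Define
$$\mathrm{cost}(\gamma)=\eta^{|V|-s}\ \bar q^{\,s-(|Y|+|Y'|)/2},\qquad\text{where }\eta=\bar q\sqrt{\ell n}.$$
Note that
$$(|V|-|Y|)+(|V|-|Y'|)\ge m.\tag{6.1}$$

A connector is *two-sided* if $X=\emptyset$, $Y$ is linked into $Y'\cup Z$, and $Y'$ is linked into $Y\cup Z$. This property does not depend on the edges inside $Y$ or inside $Y'$.

**Lemma 6.3.** Consider the tuples $(I,J,Z,T)$ with $|I|=|J|=d$, $|Z|\le d$ and $Z\subseteq V(T)\cup I\cup J$. By taking unions, they correspond bijectively to triples consisting of

- a left piece $(I,U,T_1)$ on a set $Y$,
- a left piece $(J,U',T_2)$ on a set $Y'$,
- a two-sided connector $(V,T_0,Y,Y',\emptyset,Z)$,

with $U,U',V$ pairwise disjoint. Every two-sided connector satisfies $|V|-s\ge m/2$ and $|Y|+|Y'|\le2s+|Z|$.

*Proof.* Peel from $I$ with $B=J\cup Z$. Then peel the remainder from $J$ with $B=Y\cup Z$. Every path from $Y$ to $J$ in the first remainder meets $Y'$, and $Y'$ is linked into $J$ within the second piece. So $Y$ is linked into $J\cup Z$ in the first remainder exactly when it is linked into $Y'\cup Z$ in the second. The bijection follows from Lemma 6.2.

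The first inequality follows from (6.1) and $s\le\min(|Y|,|Y'|)$. For the second, delete a minimum $Y$–$Y'$ separator. Let $Z_1$ and $Z_2$ be the parts of $Z$ still reachable from $Y$ and from $Y'$. They are disjoint. The separator together with $Z_1$ separates $Y$ from $Y'\cup Z$, so $|Y|\le s+|Z_1|$. Likewise $|Y'|\le s+|Z_2|$. ∎

A connector is *one-sided* if $Z=\emptyset$, $X\neq\emptyset$, and:

- (a) $Y$ is linked into $Y'\cup X$;
- (b) no edge lies inside $Y'$, and every vertex of $V\setminus Y'$ is joined to $Y\setminus Y'$ inside $V\setminus Y'$;
- (c) $Y'$ is the only $Y$–$Y'$ separator of size at most $|Y'|$.

This property does not depend on the edges that lie inside $Y$ but not inside $Y'$.

**Lemma 6.4.** Fix disjoint sets $Y'$ and $X\ne\emptyset$. The left pieces $(I,U,T)$ on $Y'$ with $U\supseteq X$ correspond bijectively to pairs consisting of a left piece $(I,U_1,T_1)$ on some $Y$ and a one-sided connector $(V,T_0,Y,Y',X,\emptyset)$, with $U_1\cap V=\emptyset$. Every one-sided connector satisfies $s=|Y|>|Y'|$ and $|V|-|Y'|\ge m/2$.

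*Proof.* Peel with $B=Y'\cup X$, which gives (a). We must show that the union of the smaller piece and the remainder is a left piece on $Y'$ exactly when (b) and (c) hold.

Every path from $I$ into $V$ meets $Y$, and each $y\in Y$ is joined to $I$ inside $U_1\cup\{y\}$. So (b) is equivalent to the second and third conditions of Definition 6.1. A $Y$–$Y'$ separator of the remainder separates $I$ from $Y'$ in the union. So the fourth condition implies (c).

Conversely, assume (c), and let $R$ be an $I$–$Y'$ separator of the union with $|R|\le|Y'|$. Fix $|Y|$ disjoint $I$–$Y$ paths in the smaller piece. Replace each vertex of $R_0=R\cap U_1$ by the endpoint in $Y$ of its path, and discard it if it lies on no path. The resulting set separates $Y$ from $Y'$ in the remainder, so it equals $Y'$.

Hence $R=(Y'\setminus S_0)\cup R_0$ for some $S_0\subseteq Y\cap Y'$ with $|S_0|=|R_0|$. Every $I$–$Y$ path ending in $S_0$ must meet $R_0$. Thus $(Y\setminus S_0)\cup R_0$ is an $I$–$Y$ separator of size $|Y|$. This forces $R_0=\emptyset$ and $R=Y'$.

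Finally, $Y$ is itself a $Y$–$Y'$ separator. If $|Y|\le|Y'|$, then (c) gives $Y=Y'$ and (b) gives $V=Y'$, contradicting $X\ne\emptyset$. The remaining claims follow from (a) and (6.1). ∎

### 6.2 Norm Bounds for a Single Shape

**Lemma 6.5.** Fix disjoint sets $Y_0,\Omega_1,\dots,\Omega_m\subseteq[n]$, a graph $\alpha$ on $[m]\sqcup Y_0$, and $A,B\subseteq[m]$. Assume that no vertex of $[m]\setminus(A\cup B)$ is isolated, and that there are $r$ disjoint $A$–$B$ paths inside $[m]$. For deterministic coefficients $|b(\phi)|\le1$, let
$$M(a,a')=\sum_{\phi\in\prod_j\Omega_j:\ \phi|_A=a,\ \phi|_B=a'}b(\phi)\,g_{\phi(\alpha)},$$
where $\phi$ is extended by the identity on $Y_0$.

1. $\mathbb E\|M\|^{2\ell}\le n^r(C\ell n)^{\ell(m-r)}$.
2. Suppose $m$ and $d$ are fixed, and every vertex of $[m]$ lies on some system of $r$ disjoint $A$–$B$ paths inside $[m]$. Then $\mathbb E\|M\|^{2\ell}\le C_m^\ell\, n^{r+\ell(m-r)}$.

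*Proof.* The trace of $(MM^{\mathsf T})^\ell$ is a sum over cyclic sequences $\phi_1,\dots,\phi_{2\ell}$ in which consecutive maps agree alternately on $B$ and on $A$. The sets $\Omega_j$ are disjoint. So a term has nonzero expectation only if, for each edge of $\alpha$, every pair of labels occurs an even number of times. Call such a sequence *even*. It suffices to count even sequences.

Take one of the $r$ paths, with $h$ vertices. The number of even sequences on this path with labels in $[k]$ is $\mathbb E\,\mathrm{Tr}(PP^{\mathsf T})^\ell$, where $P$ is a product of $h-1$ independent $k\times k$ sign matrices. By Fact 3.3, for $k\ge\ell$ this number is at most
$$k\,(Ck)^{\ell(h-1)}.\tag{6.2}$$

A vertex off the paths uses each of its labels at least twice, either because it lies in $A\cup B$ or because it has an edge. So it uses at most $\ell$ labels, and has at most $\binom n\ell\ell^{2\ell}\le(e\ell n)^\ell$ label sequences. Multiplying these bounds, with $k=n$, proves part 1.

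For part 2, the *pattern* of a sequence records, for each $j\in[m]$, which of its $2\ell$ labels are equal. Write the total number of classes in an even pattern as $r+\ell(m-r)-\delta$. Letting $k\to\infty$ in (6.2) shows that $\delta\ge0$.

Consider a system of $r$ disjoint paths with $h$ vertices in all. Each other vertex has at most $\ell$ classes, so the pattern has at least $r+\ell(h-r)-\delta$ classes on the system. A pattern with $\nu$ classes has at least $(2\ell)^\nu$ realizations with labels in $[4\ell]$. So (6.2) with $k=4\ell$ leaves at most $C^{\ell m}(2\ell)^\delta$ possibilities for the pattern on the system.

At most $m$ systems cover $[m]$. Hence the number of even sequences is at most
$$\sum_{\delta\ge0}\big(C^{\ell m}(2\ell)^\delta\big)^m\,n^{r+\ell(m-r)-\delta}\le2C^{\ell m^2}n^{r+\ell(m-r)}.\qquad∎$$

### 6.3 Sums over Connectors

Put $w_Y=\prod_{e\subseteq Y}(1+g_eW_e)\ge0$. Let $w_{Y,Y'}$ be the same product over all pairs lying inside $Y$ or inside $Y'$. For a function $F(Y,\theta)$ of a set $Y$ of size at most $d$ and the types on $Y$, define
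$$\|F\|^2=\sum_Y\int F^2w_Y\,d|\mu|^Y,\qquad\langle F,F'\rangle_\mu=\sum_Y\int FF'w_Y\,d\mu^Y .$$
For a family $H=(H_X)$ of such functions, put $\|H\|^2=\sum_X\|H_X\|^2$.

**Lemma 6.6.** Let $\Gamma$ be a set of connectors of cost at most $\zeta$, with coefficients $b_\gamma$. Neither $\Gamma$ nor the coefficients may depend on $G$.

1. Use the type system of Definition 4.2. Suppose the connectors are reduced, share the same $m$, and have $|V|\le2\tau$ and $|b_\gamma|\le6^{|V|}$. Then the bilinear form
$$\mathcal B(F,H)=\sum_{\gamma\in\Gamma}b_\gamma\, g_T\int F(Y,\theta)H_X(Y',\theta)\,w_{Y,Y'}W_T\prod_{z\in Z}(x_z-p)\,d\mu^V$$
satisfies $\big\|\|\mathcal B\|\big\|_{2\ell}\le2^{Cd(m+1)}\zeta$, for an absolute constant $C$.

2. Suppose $d$, $|V|$ and $|b_\gamma|$ are bounded. For functions without types, use the norm $(\sum_Y\bar q^{|Y|}F(Y)^2)^{1/2}$. Then
$$\mathcal B(F,H)=\sum_{\gamma\in\Gamma} b_\gamma\,\bar q^{|V|}g_T\,F(Y)H_X(Y')$$
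satisfies $\big\|\|\mathcal B\|\big\|_{2\ell}=O(\zeta)$. If every vertex of every connector lies on a system of $s$ disjoint $Y$–$(Y'\cup X)$ paths, then the costs may be computed with $\bar q\sqrt n$ in place of $\eta$.

*Proof.* We begin with part 1. Let $Y_0=Y\cap Y'$, and call the other $m$ vertices *free*. Choose $\pi:[n]\to[m]$ uniformly at random, omitting this step if $m=0$. The free vertices get distinct values with probability $m!/m^m\ge e^{-m}$.

When they do, name the free vertices by these values, and name the vertices of $Y_0$ by their increasing order. This turns $\gamma$ into a *shape* $\alpha$. Grouping terms by shape gives
$$\mathcal B=\frac{m^m}{m!}\,\mathbb E_\pi\sum_\alpha\mathcal B_{\pi,\alpha}.$$

Fix $\pi$ and $\alpha$, and index the types by the vertices of $\alpha$. By cancellation, the vertices outside $Y\cup Y'\cup Z$ may be taken to be ghosts. Then $|W_T\prod_z(x_z-p)|\le\rho^{k(\alpha)}$, where $k(\alpha)$ counts the edges meeting these vertices.

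Let $a$ be the product of the factors of $w_Y$ that do not occur in $w_{Y_0}$, and define $a'$ likewise from $w_{Y'}$. Then $a,a'\le2^{dm}$ and $w_{Y,Y'}=\sqrt{w_Ya}\,\sqrt{w_{Y'}a'}$.

For fixed $\theta$ and $Y_0$, the sum over placements of the free vertices equals
$$6^{|V|}\,W_T\prod_z(x_z-p)\cdot u^{\mathsf T}M_{Y_0}u'.$$
Here $u$ lists the values $F\sqrt{w_Ya}$, and $u'$ lists the values $H_X\sqrt{w_{Y'}a'}$. The matrix $M_{Y_0}$ does not depend on $\theta$. It has the form in Lemma 6.5, with
$$\Omega_j=\pi^{-1}(j)\setminus Y_0,\qquad A=Y\setminus Y_0,\qquad B=(Y'\cup X)\setminus Y_0,\qquad r=s-|Y_0|.$$

Each $Y$ has at most $2^d$ subsets $Y_0$. Therefore
$$\sum_{Y_0}\int\|u\|^2d|\mu|^V\le2^{d(m+1)}\,\bar q^{|V|-|Y|}\|F\|^2,$$
and similarly for $u'$. Cauchy–Schwarz gives
$$\|\mathcal B_{\pi,\alpha}\|\le2^{O(d(m+1))}\,\rho^{k(\alpha)}\,\bar q^{|V|-(|Y|+|Y'|)/2}\max_{Y_0}\|M_{Y_0}\|.$$

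Summing Lemma 6.5(1) over $Y_0$ bounds the $2\ell$-norm of the maximum by $n^{s/2\ell}(C\ell n)^{(|V|-s)/2}$. Also $n^{s/2\ell}\le\sqrt2$. So $\alpha$ contributes at most $2^{O(d(m+1))}\rho^{k(\alpha)}\zeta$.

It remains to sum over shapes. There are at most $(d+1)2^d16^m$ choices of $|Y_0|$ and the distinguished sets. Every edge has a free endpoint, and $|Y\cup Y'\cup Z|\le 3d$. So for each choice, the sum of $\rho^{k(\alpha)}$ over edge sets is at most
$$\big(2^{3d}(1+\rho)^{2\tau}\big)^m\le(2^{3d}e^{2d})^m.$$
This proves part 1.

Part 2 is the same computation without the types and the weights $w$. There are boundedly many shapes, and edges inside $Y$ or $Y'$ are simply kept in $\alpha$. For its last assertion use Lemma 6.5(2). ∎

### 6.4 Enforcing Disjointness

Color the vertices independently and uniformly with $1,2,3$. Let $\beta_j(U)=3^{|U|}$ if all of $U$ has color $j$, and $\beta_j(U)=0$ otherwise. Then
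$$\mathbb E_\beta[\beta_1(U)\beta_2(U')\beta_3(V)]=\mathbf 1[U,U',V\text{ are pairwise disjoint}].\tag{6.3}$$

Suppose $F$ is a sum of terms indexed by left pieces. Let $F^{(j)}$ be the same sum with each term multiplied by $\beta_j(U)$. Let $\partial_XF$ be the sum of the terms with $U\supseteq X$. Since $\mathbb E[\beta_j(U)\beta_j(U')]=3^{|U\cap U'|}=\sum_{X\subseteq U\cap U'}2^{|X|}$,
$$\mathbb E_\beta\|F^{(j)}\|^2=\sum_X2^{|X|}\|\partial_XF\|^2.\tag{6.4}$$

**Lemma 6.7.** Suppose $\big\|\|\mathcal B^\beta\|\big\|_{2\ell}\le\delta$ for every coloring. With probability at least $1-n^{-2}$ over $G$, the following holds. Whenever $F^\beta$ and $H^\beta$ are sums of terms that each depend on the colors of at most $\tau$ vertices,
$$|\mathbb E_\beta\,\mathcal B^\beta(F^\beta,H^\beta)|\le12\,\delta\,\big(\mathbb E_\beta\|F^\beta\|^2\cdot\mathbb E_\beta\|H^\beta\|^2\big)^{1/2}.$$

*Proof.* By Markov's inequality, $\mathbb E_\beta\|\mathcal B^\beta\|^{2\ell}\le(2\delta)^{2\ell}$ except with probability $4^{-\ell}\le n^{-2}$. Fix such a graph, and take all moments over the coloring.

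Put $\Phi=\|F^\beta\|^2$. Fact 3.4 and Minkowski's inequality give $\|\Phi\|_2\le27^{\tau/2}\|\Phi\|_1$. For $1/r=1-1/(2\ell)$, interpolation gives
$$\|\Phi\|_r\le\|\Phi\|_1^{1-1/\ell}\|\Phi\|_2^{1/\ell}\le6\|\Phi\|_1.$$
The same holds for $H^\beta$. Apply Hölder's inequality with exponents $2\ell,2r,2r$. ∎

## 7 Analyzing Deviations for the Signed Operator

In this section we prove Lemma 4.4. We first choose $K$ large and then $c_0$ small. By (4.2), $\eta\le2^{-(K-2)d}$. Taking $c_0$ small makes $\rho^{-d}$ smaller than any prescribed positive power of $n$. In particular we may assume that $pn\ge n^{0.4}$, $\rho^{-5d}\le n$ and $\sqrt{\bar q}\le\eta$.

For a clique form $f$, define
$$F(Y,\theta)=\sum_{\substack{(I,U,T)\text{ left piece on }Y\\|U|\le\tau}}f_I\,g_T\int x_IW_T\,d\mu^U,\tag{7.1}$$
$$\mathcal E=\|F\|^2,\qquad\mathcal E^*=\sum_X2^{|X|}\|\partial_XF\|^2.$$
If $|Y|=d$ and all types on $Y$ are $+$, then $F(Y,\theta)=f_Y$. Therefore
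$$\mathcal E^*\ge\mathcal E\ge p^d\|f\|^2\ge n^{-d}\|f\|^2.\tag{7.2}$$

The proof rests on three lemmas.

**Lemma 7.1.** For every graph $G$ and every clique form, $\langle F,F\rangle_\mu\ge\mathcal E/2$.

**Lemma 7.2.** With probability $1-O(n^{-2})$, every clique form satisfies $\mathcal E^*\le1.05\,\mathcal E$.

**Lemma 7.3.** With probability $1-O(dn^{-2})$, every clique form satisfies
$$|Q_0(f)-\langle F,F\rangle_\mu|\le(\mathcal E^*-\mathcal E)+0.1\,\mathcal E^*,\qquad|Q_i(f)|\le2^{O(d)}\bar q^{-i/2}\mathcal E^*\quad(1\le i\le d).$$

*Proof of Lemma 4.4.* The three lemmas give $Q_0(f)\ge\mathcal E/3$, which is positive for $f\neq0$ by (7.2). Since $\bar q\ge n^{-0.6}$, they also give $|Q_i(f)|\le2^{O(d)}n^{0.3i}Q_0(f)$. For small $c_0$, this is at most $n^{0.35i}Q_0(f)$. ∎

### 7.1 The Ghosts Outweigh the Negative Type

*Proof of Lemma 7.1.* Fix $Y$ and $u\in Y$, and let
$$h(\theta_u)=\int F(Y,\theta)^2\,w_Y\,d|\mu|^{Y\setminus\{u\}}\ \ge0 .$$
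We claim that $h(-)$ is at most $\Lambda$ times the average of $h$ over the ghost types.

Expand $F^2w_Y$. Terms in which $u$ belongs to one of the two sets $I$ vanish, both when $u$ is a ghost and when it has type $-$. In each of the two pieces, the vertices of $U\cap I$ have type $+$. The other vertices of $U$ are ghosts, by cancellation. Split each term further according to which vertices of $Y\setminus\{u\}$ are ghosts.

Each resulting term is a constant times the integral of a product of edge weights, over at most $2\tau+d\le3\tau$ ghost variables. At most $3d$ of its edges join $u$ to a signed vertex: at most $d$ from each piece, and at most $d$ from $w_Y$.

Let $\theta_u=(t,\xi)$, and split each integral according to the relative order of all the ranks. An order with $a$ ranks below $t$ and $b$ ranks above $t$ has volume $t^a(1-t)^b/(a!\,b!)$. Given the order, the integrand does not depend on the ranks and is a monomial in the strengths. So $h(t,\xi)$ is a polynomial, of degree at most $3\tau$ in $t$.

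At $t=0$, only the orders with $a=0$ remain. In these orders, an edge from $u$ to another ghost has the strength of that ghost, exactly as if $u$ had type $-$. An edge from $u$ to a signed vertex has weight $\xi$, where type $-$ would give weight $1$. Hence $P(\xi)=h(0,\xi)$ has degree at most $3d$, and $P(1)=h(-)$.

We now apply Fact 3.2 three times:
$$h(-)\le(4/\rho)^{3d}\max_{[0,\rho]}P\le(4/\rho)^{3d}\cdot72d^2\cdot\mathbb E_\xi\, h(0,\xi)\le\Lambda\,\mathbb E_{t,\xi}\,h(t,\xi).$$
This proves the claim.

It follows that the event $\theta_u=-$ carries at most a fraction $p\Lambda/q=1/(4d)$ of $\int F^2w_Y\,d|\mu|^Y$. The assignments with some negative type therefore carry at most a quarter of it. So the signed integral is at least half of the unsigned one. Sum over $Y$. ∎

### 7.2 Truncation Errors

Both remaining proofs use the following estimate, in which $(a)_+=\max(a,0)$:
$$\Sigma:=\sum_{T:\ \tau/2\le|V(T)|\le4\tau}(3\bar q^2)^{|V(T)|}\rho^{(|T|-5d^2)_+}\le n^{-50d}.\tag{7.3}$$
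Indeed, on a given set of $v\le4\tau$ vertices,
$$\sum_T\rho^{(|T|-5d^2)_+}\le\rho^{-5d^2}(1+\rho)^{v^2/2}\le n^de^{2dv}.$$
So $\Sigma\le n^d\sum_{v\ge\tau/2}(3\eta^2e^{2d})^v$, which proves (7.3) for large $K$.

### 7.3 Proof of Lemma 7.2

For $X\ne\emptyset$, split every piece in $\partial_XF(Y',\cdot)$ by Lemma 6.4. Relax the condition $|U|\le\tau$ to the two conditions $|U_1|\le\tau$ and $|V|\le2\tau$. This adds a function $R_X$, which is a sum over some pieces with $\tau<|U|\le3\tau$.

We first bound $R_X$. For fixed $I$ and $Y'$, a piece is determined by $T$, and $|U|$ differs from $|V(T)|$ by at most $d$. By cancellation, the integral attached to the piece is at most $\bar q^{|U|}\rho^{(|T|-5d^2)_+}$. Apply Cauchy–Schwarz in $I$, the bound $w_{Y'}\le2^{d^2}$, and orthogonality of the $g_T$. This gives
$$\sum_X2^{|X|}\|R_X\|^2\le\Xi\,\|f\|^2,\qquad\mathbb E\,\Xi\le n^d(2n)^d\,2^{d^2}3^d\,\bar q^{-2d}\,\Sigma\le n^{-40d},$$
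where $\Xi$ does not depend on $f$. By Markov's inequality and (7.2), the left side is at most $0.01\,\mathcal E$ for all $f$, except with probability $n^{-2}$.

Next we pair the relaxed sum with a test family $H$. Summing over the edges that lie inside $Y$ but not inside $Y'$ turns $w_{Y'}$ into $w_{Y,Y'}$. By (6.3),
$$\sum_{X\ne\emptyset}2^{|X|/2}\langle\partial_XF+R_X,\ H_X\rangle_\mu=\mathbb E_\beta\,\mathcal B^\beta(F^{(1)},H).$$
Here $\mathcal B^\beta$ is the form of Lemma 6.6(1), summed over all reduced one-sided connectors with $|V|\le2\tau$, with coefficients $b_\gamma=2^{|X|/2}\beta_3(V)$.

These connectors have $m\ge1$. By Lemma 6.4, their cost is
$$\eta^{|V|-|Y|}\,\bar q^{(|Y|-|Y'|)/2}\le\eta^{|V|-|Y'|}\le\eta^{m/2}.$$
For large $K$,
$$\sum_{m\ge1}2^{Cd(m+1)}\eta^{m/2}\le\frac1{240}.\tag{7.4}$$
Apply Lemma 6.7 and (6.4), and take the supremum over $\|H\|\le1$. The sign of $\mu^{Y'}$ can be absorbed into $H$. We obtain
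$$\sqrt{\mathcal E^*-\mathcal E}\le0.05\sqrt{\mathcal E^*}+0.1\sqrt{\mathcal E}\le0.15\sqrt{\mathcal E^*}.$$
This implies $\mathcal E^*\le1.05\,\mathcal E$. ∎

### 7.4 Proof of Lemma 7.3

Expand $Q_i(f)$ over $I,J,Z,T$. When $|V(T)\cup I\cup J\cup Z|\le\tau$, the coefficient of $f_If_Jg_T$ is given by (4.1) with $S=I\cup J$.

Let $\hat Q_i(f)$ be the sum with the coefficients (4.1), taken over the triples of Lemma 6.3 with $|Z|=i$, $|U|,|U'|\le\tau$ and $|V|\le2\tau$. Write
$$Q_i(f)-\hat Q_i(f)=\sum_{I,J}f_If_J\,\Delta_i(I,J).$$
Only sets $T$ with $\tau-3d\le|V(T)|\le4\tau$ occur in $\Delta_i(I,J)$. Each has coefficient at most $2(2n)^d\bar q^{|V(T)|}\rho^{(|T|-5d^2)_+}$ in absolute value. By (7.3), $\mathbb E\|\Delta_i\|_{\mathrm F}^2\le n^{-40d}$. So, except with probability $n^{-2}$, we have $|Q_i(f)-\hat Q_i(f)|\le0.05\,\mathcal E$ for all $f$.

In $\hat Q_i$, the edges inside $Y$ or inside $Y'$ sum to $w_{Y,Y'}$. Consider first the terms with $i=0$ and $m=0$, so that $V=Y=Y'$. Since $\mathbf 1[U\cap U'=\emptyset]=\sum_{X\subseteq U\cap U'}(-1)^{|X|}$, these terms total
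$$\sum_X(-1)^{|X|}\langle\partial_XF,\partial_XF\rangle_\mu.\tag{7.5}$$
This differs from $\langle F,F\rangle_\mu$ by at most $\mathcal E^*-\mathcal E$.

By (6.3), the other terms total $\mathbb E_\beta\,\mathcal B_i^\beta(F^{(1)},F^{(2)})$. Here $\mathcal B_i^\beta$ is the form of Lemma 6.6(1), summed over the corresponding reduced two-sided connectors, with $b_\gamma=\beta_3(V)$. By Lemma 6.3, their cost is at most $\eta^{m/2}\bar q^{-i/2}$.

For $i=0$ only $m\ge1$ occurs, so (7.4) and Lemma 6.7 give the bound $0.05\,\mathcal E^*$. For $i\ge1$ the value $m=0$ also occurs, and the bound is $2^{O(d)}\bar q^{-i/2}\mathcal E^*$. ∎

## 8 Analyzing Deviations for the Fixed-Degree Operator

In this section we prove Lemma 5.3. Call a left piece *admissible* if $|X|\le\varphi(|N(X)|)$ for all $X\subseteq U\setminus I$. Define $F$ by (7.1), with the sum restricted to admissible pieces and with the type system of Definition 5.2.

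Two pieces are in the same *class* if some isomorphism between them preserves $I$ and is increasing on $Y$. Let $\sigma$ range over the classes of admissible pieces with no edge inside $I$. There are boundedly many. Put
$$F_\sigma(Y)=\sum_{(I,U,T)\text{ on }Y\text{ in class }\sigma}p^{|U\cap I|}q^{|U\setminus I|}f_I\,g_T .$$

Edges inside $I$ affect neither Definition 6.1 nor admissibility. They have $g_e=1$ whenever $f_I\neq0$. Writing $A_\sigma=I\cap Y$, we therefore have
$$F(Y,\theta)=\sum_\sigma t_\sigma(\theta,W)\,F_\sigma(Y),\qquad t_\sigma=2^{\binom d2-\binom{|A_\sigma|}2}\,x_{A_\sigma}\cdot\operatorname{avg}W_T.\tag{8.1}$$
The average is over $+$ types on $U\cap I$ and ghost types on $U\setminus I$. Define
$$\mathcal D=\sum_{Y,\sigma}p^{|A_\sigma|}q^{|Y\setminus A_\sigma|}F_\sigma(Y)^2.$$
Define $\mathcal D^*$ in the same way, with $\sum_X2^{|X|}(\partial_XF_\sigma(Y))^2$ in place of $F_\sigma(Y)^2$. As in (7.2), $\mathcal D\ge p^d\|f\|^2$.

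We need three lemmas.

**Lemma 8.1.** In Lemma 6.3, suppose $Z=\emptyset$ and $V=Y=Y'$. Then $(T,I\cup J)$ is admissible if and only if both pieces are admissible.

**Lemma 8.2.** There are $\kappa,c_1>0$, depending only on $d$, such that $p=\kappa q$ implies $\mathbb E_W\langle F,F\rangle_\mu\ge c_1\mathcal D$.

**Lemma 8.3.** In Lemma 6.3, suppose $d\le3$, $Z=\emptyset$, and $(T,I\cup J)$ is admissible. Then every vertex of the connector lies on a system of $s$ disjoint $Y$–$Y'$ paths.

*Proof of Lemma 5.3.* Fix $\kappa$ as in Lemma 8.2. Implied constants may depend on $d$ and $\kappa$, but not on $\varepsilon$. We apply Lemmas 6.6(2) and 6.7 a bounded number of times, so the total failure probability is $O(n^{-2})$.

First split the pieces in $\partial_XF_\sigma$ by Lemma 6.4. The smaller piece is admissible and has no edge inside $I$. Its class and the connector determine the class of the union. One-sided connectors of bounded size have cost at most $\sqrt{\bar q}\,(\log n)^{O(1)}=o(1)$. Pair with a test family as in Section 7.3, separately for each $\sigma$ and each class of the smaller piece. There is no truncation error, and we get
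$$\mathcal D^*-\mathcal D=o(\mathcal D^*).$$

Now expand $Q_i(f)$ over $I,J,Z,T$. Adding to $S$ a vertex outside $V(T)$ does not affect admissibility. So, as in (4.1), only $Z\subseteq V(T)\cup I\cup J$ contributes. The coefficient of $f_If_Jg_T$ is $O(\bar q^{|V(T)\cup I\cup J|})$ and is invariant under relabeling. It vanishes unless $(T,I\cup J\cup Z)$ is admissible.

Split each contributing term by Lemma 6.3. Both pieces are admissible, and the coefficient depends only on their classes and on the connector. After summing out the edges of the pieces that lie inside $I$ or inside $J$, (6.3) expresses $Q_i(f)$ as a bounded sum of terms
$$\mathbb E_\beta\,\mathcal B^\beta(F^{(1)}_\sigma,F^{(2)}_{\sigma'}),$$
with each $\mathcal B^\beta$ as in Lemma 6.6(2). There are three cases.

- **$i\ge1$.** The costs are at most $\bar q^{-i/2}(\log n)^{O(1)}$. Thus $|Q_i(f)|\le n^{i/4+o(1)}\mathcal D^*$.

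- **$i=0$ and $m\ge1$.** If $q=\varepsilon/\sqrt{n\log n}$, then $\eta=O(\varepsilon)$ and the costs are $O(\sqrt\varepsilon)$. If $d\le3$ and $q=\varepsilon/\sqrt n$, Lemma 8.3 lets us replace $\eta$ by $\bar q\sqrt n=O(\varepsilon)$. In both situations these terms total $O(\sqrt\varepsilon)\,\mathcal D^*$.

- **$i=0$ and $m=0$.** By Lemma 8.1, these terms total exactly the expectation of (7.5) over $W$. By Lemma 8.2 and (8.1), this is at least $c_1\mathcal D-O(\mathcal D^*-\mathcal D)$.

For small $\varepsilon$ we get $Q_0(f)\ge c_1\mathcal D/2$. Stability follows. ∎

### 8.1 Proofs of Remaining Lemmas

*Proof of Lemma 8.1.* A subset of $U\setminus I$ or of $U'\setminus J$ has the same neighbors in its piece as in the union. This proves one direction. It also proves the other direction for sets $X$ that lie inside $U$ or inside $U'$.

Take any other $X\subseteq V(T)\setminus(I\cup J)$. Let $X_1,X_0,X_2$ be its parts in $U,Y,U'$. Put $b=|N(X)|$, $N_1=N(X)\cap U$ and $N_2=N(X)\cap U'$. We claim that $|N_1|,|N_2|>|X_0|$.

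If $X_0\ne\emptyset$, then $(Y\setminus X_0)\cup N_1$ is an $I$–$Y$ separator other than $Y$, so it is larger than $Y$. If $X_0=\emptyset$, then $X_1\ne\emptyset$, and a path from $X_1$ to $I$ inside $U$ meets $N_1$. The same arguments apply to $N_2$, which proves the claim.

Hence $|N(X_1)|\le b-|N_2|+|X_0|\le b-1$, and likewise for $X_2$. So $|X|\le2\varphi(b-1)+|X_0|$. This is at most $\varphi(b)$, because $|X_0|\le d$ and $X_0\ne\emptyset$ forces $b\ge4$. ∎

*Proof of Lemma 8.2.* In this proof all constants depend only on $d$. Fix $Y$ and $A\subseteq Y$. Let $\theta^A$ assign distinct $+$ types to $A$ and distinct ghost types to $Y\setminus A$.

We claim that the polynomials $W\mapsto t_\sigma(\theta^A,W)$ with $A_\sigma=A$ are linearly independent. No edge of such a piece joins two signed vertices, so every edge contributes a variable.

Suppose there is a nontrivial linear relation. Among the classes that occur in it, take $\sigma$ with the most non-isolated vertices in $U$. Give these vertices distinct types not used on $Y$. The resulting monomial is a copy of $T$ drawn on the types.

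If this monomial occurs in $t_{\sigma'}$ for a class $\sigma'$ in the relation, then the non-isolated vertices of its set $U$ cover all the new types. By maximality they do so bijectively. The isolated vertices of $U$ lie in $I$, and $|I|=d$ determines their number. So $\sigma'=\sigma$, and the monomial cannot cancel. This proves the claim.

Only classes with $A_\sigma\subseteq A$ contribute to $F(Y,\theta^A)$. Linear independence therefore gives
$$\sum_{A_\sigma=A}F_\sigma(Y)^2\le C\,\mathbb E_WF(Y,\theta^A)^2+C\sum_{A_\sigma\subsetneq A}F_\sigma(Y)^2 .$$
If $A$ is not a clique, the left side is zero. If it is a clique, then $w_Y(\theta^A)\ge2^{-d^2}$.

Multiply by $p^{|A|}q^{|Y\setminus A|}$, which is a constant times the mass of $\theta^A$. Induct on $|A|$, using $p\le q$, and sum over $Y$. This shows that the assignments with no negative type contribute at least $2c_1\mathcal D$ to $\mathbb E_W\langle F,F\rangle_\mu$, for some $c_1>0$.

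Now take an assignment with $+$ types exactly on $A$ and at least one negative type. Its absolute mass is at most $\kappa\,p^{|A|}q^{|Y\setminus A|}$. It involves only classes with $A_\sigma\subseteq A$. So all such assignments together contribute at most $C\kappa\mathcal D$ in absolute value. Take $\kappa=\min(1,c_1/C)$. ∎

*Proof of Lemma 8.3.* Here $s=|Y|=|Y'|\le3$. Fix $s$ disjoint $Y$–$Y'$ paths. They cover $Y\cup Y'$.

Choose disjoint vertex sets $P_1,\dots,P_s$ containing these paths, with the largest possible union, subject to two rules. For a trivial path, $P_j$ is its single vertex. For any other path, the graph induced on $P_j$ must become 2-connected when a new vertex is joined to the two ends of the path. The paths themselves satisfy these rules.

Suppose some vertex of the connector is not covered, and let $X$ be a connected component of the uncovered vertices. It is disjoint from $I\cup J$, and all its neighbors lie in $\bigcup_jP_j$. By admissibility it has at least four neighbors, so two of them lie in the same $P_j$. A path through $X$ between these two is an ear, and adding an ear preserves 2-connectivity. This contradicts maximality.

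So every vertex $v$ lies in some $P_j$. If the $j$th path is nontrivial, then $v$ and the new vertex lie on a common cycle. This gives a path through $v$ inside $P_j$ between the two ends. Together with the other $s-1$ paths, it forms the required system. ∎

## References

- [AKS98] N. Alon, M. Krivelevich, B. Sudakov. Finding a large hidden clique in a random graph. SODA 1998.
- [AMP16] K. Ahn, D. Medarametla, A. Potechin. Graph matrices: norm bounds and applications. arXiv:1604.03423.
- [BE95] P. Borwein, T. Erdélyi. *Polynomials and Polynomial Inequalities*. Springer, 1995.
- [BHK+16] B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. arXiv:1604.03084.
- [DM15] Y. Deshpande, A. Montanari. Improved sum-of-squares lower bounds for hidden clique and hidden submatrix problems. arXiv:1502.06590.
- [FK03] U. Feige, R. Krauthgamer. The probable value of the Lovász–Schrijver relaxations for maximum independent set. *SIAM J. Comput.* 32, 2003.
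- [HKP15] S. Hopkins, P. Kothari, A. Potechin. SoS and planted clique: tight analysis of MPW moments at all degrees and an optimal lower bound at degree four. arXiv:1507.05230.
- [JPR+21] C. Jones, A. Potechin, G. Rajendran, M. Tulsiani, J. Xu. Sum-of-squares lower bounds for sparse independent set. arXiv:2111.09250.
- [Juh82] F. Juhász. The asymptotic behaviour of Lovász' ϑ function for random graphs. *Combinatorica* 2, 1982.
- [MPW15] R. Meka, A. Potechin, A. Wigderson. Sum-of-squares lower bounds for planted clique. arXiv:1503.06447.
- [OD14] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
- [Pan21] S. Pang. SOS lower bound for exact planted clique. ECCC TR21-070.
- [PR20] A. Potechin, G. Rajendran. Machinery for proving sum-of-squares lower bounds on certification problems. arXiv:2011.04253.
- [PX26] A. Potechin, J. Xu. Sharp Lovász-theta bounds on random graphs. arXiv:2609.30064.
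- [RS15] P. Raghavendra, T. Schramm. Tight lower bounds for planted clique in the degree-4 SOS program. arXiv:1507.05136.
- [Ver18] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.
- [XFQT26] H. Xu, S. Fu, Y. Qiao, D. Tao. Sharp norms from finite structure: graph matrices and structured chaoses. arXiv:2609.14266.
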